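\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\SP}{\mathbb S^2}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ld}{\lambda}
\newcommand{\vep}{\varepsilon}
\newcommand{\dis}{\mathfrak d}
\newcommand{\bad}{\mathcal B}

\title{Condensation in finite time for the Boltzmann equation for Bose--Einstein particles with anisotropic initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\bf Abstract.} We prove that, below the critical temperature, the spatially homogeneous Boltzmann equation for Bose--Einstein particles forms a Dirac mass in finite time from anisotropic initial data of any size. Solutions are continued past blow-up by cutting off the equation at occupation number $K$ and letting $K\to\infty$. Suppose that the kernel behaves like $|v-v_*|^\gamma$ at small relative velocity, with $\gamma\ge0$ below a positive threshold, and that the datum is even. Then every limit develops an atom at zero velocity, whose mass is asymptotically at least that of the equilibrium condensate. For kernels bounded below near zero relative velocity we need no symmetry: that mass gathers in one ball of radius $CK^{-1/3}$ in a time independent of $K$. The proof combines a multi-step iteration of collisions with an entropy carrying a singular weight. The hard sphere exponent $\gamma=1$ is not reached.

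{\bf Keywords.} Boltzmann equation; Bose--Einstein condensation; Anisotropic solutions; Entropy dissipation; Iteration of collisions

\tableofcontents

\section{Introduction}

The velocity distribution $f=f(t,v)\ge0$ of a dilute, spatially homogeneous Bose gas is governed by the equation of Nordheim and Uehling--Uhlenbeck. With Planck's constant scaled to one, it reads
\begin{equation}\label{BN}
\partial_tf=\iint_{\R^3\times\SP}B(v-v_*,\sigma)\Lambda\dd\sigma\dd v_*,
\end{equation}
where
\[
\Lambda=f'f_*'(1+f+f_*)-ff_*(1+f'+f_*'),
\]
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
The kernel $B(z,\sigma)$ is a measurable function of $|z|$ and $|\langle z,\sigma\rangle|$. We always assume that, for some $a>0$ and $\gamma\ge0$,
\begin{equation}\label{lower}
B(z,\sigma)\ge a|z|^\gamma\ \text{ for }|z|\le1,\qquad \inf_{1\le|z|\le R,\ \sigma\in\SP}B(z,\sigma)>0\ \text{ for all }R>1.
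\end{equation}
With $\gamma=0$ this includes Maxwellian and soft potentials, with or without angular cutoff, and the unitarity limit $B=1/|z|$. In our first theorem we also assume
\begin{equation}\label{upper}
B(z,\sigma)\le b(|z|^\gamma+|z|).
\end{equation}
Examples are the hard potentials $B=|z|^\gamma$ and the kernels $|z|^\gamma+|z|$, which behave like hard spheres at large relative velocity.

Below the critical temperature, the equilibrium of \eqref{BN} is a Bose--Einstein distribution plus a Dirac mass, the condensate. The basic dynamical question is whether this Dirac mass is created in finite time. For isotropic solutions the answer is known. Lu \cite{Lu04,Lu05} constructed global measure solutions and studied their long time behavior. Escobedo and Vel\'azquez \cite{EV14,EV15} and Lu \cite{Lu13} proved condensation in finite time for hard spheres. Cai and Lu \cite{CL19,CL26} and Luo and Liu \cite{LuoLiu} treated kernels that vanish faster at zero relative velocity. These works use the reduction to the energy variable. There the cubic term is bounded on measures, and it has a sign when tested against convex functions.

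Neither property survives without isotropy. The cubic term counts right angles among triples of velocities, and it is not bounded in terms of mass and energy. For anisotropic data, Briant and Einav \cite{BE} proved local well-posedness. Li and Lu \cite{LL} proved global existence under a smallness condition which forces a very high temperature. Staffilani and Tran \cite{ST} obtained non-radial condensation for a different model, a three-wave kinetic equation. As far as we know, the formation of a Dirac mass has not been proved for anisotropic solutions of \eqref{BN}, for any kernel.

Our aim is to prove it at every temperature below the critical one, for all data of finite mass and energy that are even, and, for $\gamma=0$, without any symmetry. We first explain how solutions are continued past blow-up.

\subsection{Definition of solutions}

We write $L^1_s$ for the $L^1$ space on $\R^3$ with weight $(1+|v|^2)^{s/2}$. For $K\ge\max\{1,a\}$, a \emph{cutoff equation of level $K$} is an equation
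\begin{equation}\label{cut}
\partial_tf=\iint_{\R^3\times\SP}B_K\,\Theta\,\Lambda\dd\sigma\dd v_* .
\end{equation}
Here $B_K$ is a kernel with $\min\{B,K\}\le B_K\le B$. The factor $\Theta=\Theta(f,f_*,f',f_*')\in[0,1]$ is measurable, symmetric within each of the two pairs, and symmetric under their exchange. We require that
\begin{equation}\label{Theta}
\Theta=1\qquad\text{whenever}\qquad\max\{f',f_*'\}\le\max\big\{K,\tfrac12\min\{f,f_*\}\big\}.
\end{equation}
Both $B_K$ and $\Theta$ may depend on time.

Thus $\Theta$ can damp a collision only if both pairs contain an occupation number above $K$. Even then it cannot damp a collision between two highly occupied states and two much less occupied ones. Equation \eqref{cut} plays the role of the intermediate equation of \cite{LL}. We use this form because it has the same entropy as \eqref{BN}. The original equation is a cutoff equation of every level.

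\begin{definition}\label{defsol}
A \emph{cutoff solution of level $K$} is a function $f$ on $[0,\infty)\times\R^3$ which is locally absolutely continuous in $t$ for almost every $v$, solves an equation \eqref{cut} almost everywhere, and has the following properties for every $T$. It is bounded in $L^1_2$ on $[0,T]$, it satisfies $c_Te^{-|v|^2/c_T}\le f\le1/c_T$ there for some $c_T>0$, and
\[
\int_0^T\!\!\iiint B_Kff_*(1+|v|^2+|v_*|^2)\dd\sigma\dd v_*\dd v\dd t<\infty .
\]

Let $0\le f_0\in L^1_2$. A \emph{limit solution} with datum $f_0$ is a weak-$*$ limit $(F_t)_{t>0}$, in $L^\infty((0,\infty);\mathcal M(\R^3))$, of cutoff solutions of levels $K_j\to\infty$ whose initial data converge to $f_0$ in $L^1_2$ and have the same mass and energy as $f_0$.
\end{definition}

We call a subgroup $G$ of $O(3)$ \emph{centering} if it fixes no nonzero vector. The main example is $G=\{I,-I\}$, whose invariant functions are the even ones. A limit solution is called $G$-invariant if it is a limit of $G$-invariant cutoff solutions.

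Limit solutions exist for every datum, and $G$-invariant ones exist for every $G$-invariant datum (Proposition \ref{exist}). They can be chosen to extend a given classical solution (Remark \ref{extend}).

\subsection{Moments and kinetic temperature}

After a translation we may assume that $\int vf_0\dd v=0$. Put
\[
N=\int f_0\dd v>0,\qquad E=\int|v|^2f_0\dd v,\qquad N_c=\zeta(3/2)\Big(\frac{2\pi E}{3\zeta(5/2)}\Big)^{3/5}.
\]
The number $N_c$ is the mass of the distribution $(e^{\beta|v|^2}-1)^{-1}$ whose second moment is $E$. The ratio of the kinetic temperature to the critical one is $\overline T/\overline T_c=(N_c/N)^{5/3}$; see \cite{Lu05,LL}. We assume throughout that $\overline T<\overline T_c$. The equilibrium condensate then has mass
\[
n_c=N-N_c>0 .
\]

\subsection{Main results}

\begin{theorem}\label{thm1}
There is an absolute constant $c_*>0$ with the following property. Let $B$ satisfy \eqref{lower} and \eqref{upper} with
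\[
0\le\gamma<\gamma_0:=c_*\,a/b .
\]
Let $G$ be centering, let $0\le f_0\in L^1_2$ be $G$-invariant with $\overline T<\overline T_c$, and let $F$ be any $G$-invariant limit solution. Then
\begin{equation}\label{annulus}
\int_t^{t+1}F_\tau\big(\{0<|v|<\rho\}\big)^2\dd\tau\le C\rho^{\gamma_0-\gamma}\qquad(t\ge0,\ 0<\rho\le1/4).
\end{equation}
Moreover, for every $\vep>0$ there is $J_\vep<\infty$ such that
\begin{equation}\label{atom}
\int_k^{k+1}\big(n_c-F_t(\{0\})\big)_+\dd t\le\vep
\end{equation}
for all but at most $J_\vep$ integers $k\ge0$. The constants $C$ and $J_\vep$ depend on the datum only through $N$ and $E$.
\end{theorem}

Taking $\vep=n_c/2$, we see that a Dirac mass is present on a set of times of positive measure before a time depending only on $B$, $N$ and $E$.

When $\gamma=0$, neither the symmetry nor the upper bound is needed.

\begin{theorem}\label{thm2}
Let $B$ satisfy \eqref{lower} with $\gamma=0$, and let $N>N_c$. For every $\vep>0$ there are $T_\vep,K_\vep<\infty$, depending only on $\vep,B,N,E$, with the following property. Every cutoff solution of level $K\ge K_\vep$, with mass $N$ and second moment $E$, satisfies
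\begin{equation}\label{micro}
\sup_{p\in\R^3}\int_{|v-p|\le C(N/K)^{1/3}}f(t,v)\dd v\ge n_c-\vep
\end{equation}
for all $t$ outside a set of measure at most $T_\vep$. Here $C$ is an absolute constant.

Consequently, for any sequence of such solutions $f^j$ with $K_j\to\infty$, and all $t$ outside a set of measure at most $T_\vep$, some narrow limit point of $f^j(t)$ has an atom of mass at least $n_c-\vep$.
\end{theorem}

Up to a constant, $(N/K)^{1/3}$ is the radius of a ball in which the mass $N$ has density $K$. So \eqref{micro} says that the concentration proceeds all the way to the scale of the cutoff.

\begin{corollary}\label{blow}
Under the assumptions of Theorem \ref{thm1}, suppose also that $f_0\ge ce^{-|v|^2/c}$ for some $c>0$. Then \eqref{BN} has no $G$-invariant mild solution in $L^\infty_{\rm loc}([0,\infty);L^1_3\cap L^\infty)$ with datum $f_0$.
\end{corollary}

\begin{remark}
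The symmetry in Theorem \ref{thm1} only fixes the position of the condensate. The datum may be arbitrarily far from isotropic, and nothing is assumed about its concentration near zero.
\end{remark}

\begin{remark}
Our results fall short of the hard sphere model. The constant $c_*$ is very small, so $\gamma=1$ is not covered. The following heuristic suggests that this case needs a further idea. For hard spheres, the cubic part of \eqref{BN} has the formal stationary solution $|v|^{-3}$, the Kolmogorov--Zakharov energy spectrum \cite{ZLF}. It has the same mass in every dyadic shell, so it just fails a bound like \eqref{annulus}. It is sustained by an energy source at the origin, which a weighted entropy does not detect.

We also do not prove that limit solutions are unique, or identify an equation that they satisfy after blow-up. Instead, the theorems hold for all the cutoffs \eqref{cut} and all their limits.
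\end{remark}

\subsection{Strategy and organization of the paper}

As in the isotropic proofs \cite{EV14,Lu13,LuoLiu}, we combine two facts. At late times the mass $n_c$ lies in a small ball, and mass cannot stay long at a small positive distance from the center of that ball. The difficulty is to prove the second fact without convexity.

Our main estimate bounds the mass of close pairs of particles by the entropy dissipation, uniformly over all scales. Fix a highly occupied velocity $p$ and suppose that little entropy is dissipated. Then any highly occupied set near $p$, however thin, spreads to a whole ball around $p$ in five collisions. Further collisions enlarge this ball, and its volume grows faster than its occupation number falls. Hence the mass at one scale is dominated by the mass at a larger scale, and this term can be absorbed. The use of several collisions to fill a ball goes back to Carleman's lower bounds; see \cite{PW}. It is also related to the multi-step iteration of the gain operator in \cite{LL}.

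For $\gamma=0$, this estimate and the $H$-theorem suffice. For $\gamma>0$ they do not, since a cluster of size $s$ dissipates entropy only at the rate $s^\gamma$. We then insert the weight $|v|^{-\kappa}$ into the entropy. The resulting error is at most quadratic in $f$, and carries a factor $\kappa$. For small $\kappa$ our main estimate absorbs it, as in the hole-filling argument of elliptic theory. The rate $s^\gamma$ improves to $s^{\gamma-\kappa}$.

Section 2 contains pointwise and geometric lemmas. Cutoff solutions are constructed in Section 3. Section 4 proves the main estimate, and Section 5 treats the weighted entropy. The theorems are proved in Section 6.

\section{Some properties of collisions}

We write $(v_1,v_2,v_3,v_4)=(v,v_*,v',v_*')$, $\mathrm dm=\mathrm d\sigma\dd v_*\dd v$, $\psi_i=\psi(v_i)$ and
\[
\Delta\psi=\psi_1+\psi_2-\psi_3-\psi_4 .
\]
The four velocities form a rectangle with diagonals $\{1,2\}$ and $\{3,4\}$. The vertex opposite to $i$ is denoted by $i'$. The measure $B\dd m$ is invariant under the symmetries of the rectangle. Constants $C,c$ are absolute unless a dependence is indicated.

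\subsection{Pointwise inequalities}

For $0<f<\infty$ put $h=\log(1+1/f)$. Then
\begin{equation}\label{hf}
f\le\frac1h,\qquad f\ge\frac1{2h}\ \text{ if }h\le1,\qquad1+f\ge\max\Big\{1,\frac1h\Big\},\qquad f(1+f)h^2\le1 .
\end{equation}
The dissipation of one collision is $\dis=\Lambda\,\Delta h\ge0$. If $\delta:=-\Delta h\ge0$ and $P:=f_1f_2(1+f_3)(1+f_4)$, then
\begin{equation}\label{Pd}
\Lambda=-P(1-e^{-\delta}),\qquad\dis=P(1-e^{-\delta})\delta\ge cP\min\{\delta,\delta^2\},\qquad\Lambda^2\le P\dis .
\end{equation}
When $\Delta h\ge0$, the same relations hold with the pairs exchanged and the sign of $\Lambda$ reversed.

\begin{lemma}\label{updown}
{\rm(i)} If $h_1,h_2\le\ld$ and $h_3+h_4\ge3\ld$, then $\dis\ge cf_1f_2$.

{\rm(ii)} If $h_3,h_4\le\ld\le1$ and $h_2\ge9\ld/4$, then $\dis\ge cf_1/\ld$.
\end{lemma}

\begin{proof}
(i) Put $x=\min\{1,h_3+h_4\}$. Then $\delta\ge x/3$, and $(1+f_3)(1+f_4)\ge x^{-2}$ by \eqref{hf}. Now apply \eqref{Pd}.

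(ii) Here $\Delta h\ge h_2/9$. Therefore
\[
\dis\ge cf_3f_4(1+f_1)(1+f_2)\min\{h_2,h_2^2\}\ge c\ld^{-2}f_1h_2\ge cf_1/\ld .\qedhere
\]
\end{proof}

The next lemma shows that a weight in the entropy produces no cubic error.

\begin{lemma}\label{weightpt}
Let $\chi_1,\dots,\chi_4\ge1$, $\chi_{\min}=\min_i\chi_i$ and $\omega_{kl}=(\chi_k-\chi_l)^2/\min\{\chi_k,\chi_l\}$. Then
\begin{equation}\label{wpt}
\Lambda\,\Delta(\chi h)\ge\tfrac12\chi_{\min}\dis-C\sum f_if_j\,\omega_{kl}-C\sum_{i=1}^4(\chi_i-1)^2f_{i'} .
\end{equation}
The first sum runs over the six pairs $\{i,j\}$, and $\{k,l\}$ is the complementary pair.
\end{lemma}

\begin{proof}
By symmetry we may assume $\Delta h\le0$ and $f_4\le f_3$. The left side of \eqref{wpt} is then $|\Lambda|(\chi_3h_3+\chi_4h_4-\chi_1h_1-\chi_2h_2)$. By \eqref{Pd}, for any $x$ and any $\chi_0>0$,
\begin{equation}\label{young}
|\Lambda x|\le\tfrac12\chi_0\dis+Px^2/(2\chi_0).
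\end{equation}

{\bf Case 1:} $f_3\ge1$. The left side equals $\chi_4\dis+|\Lambda|x$, where
\[
x=(\chi_3-\chi_4)h_3-(\chi_1-\chi_4)h_1-(\chi_2-\chi_4)h_2 .
\]
We have $Ph_3^2\le f_1f_2(1+f_3)^2h_3^2\le4f_1f_2$. Next, $h_1\le h_3+h_4\le2h_4$ and $1+f=(1-e^{-h})^{-1}$, so $1+f_4\le2(1+f_1)$. With \eqref{hf} this gives
\[
Ph_1^2\le\frac{f_2(1+f_3)(1+f_4)}{1+f_1}\le4f_2f_3 .
\]
Likewise $Ph_2^2\le4f_1f_3$. Apply \eqref{young} with $\chi_0=\chi_4$.

{\bf Case 2:} $f_3<1$. Put $\chi_0=\min\{\chi_3,\chi_4\}\ge1$. The left side is at least
\[
\chi_0\dis-|\Lambda|\big((\chi_1-1)h_1+(\chi_2-1)h_2\big).
\]
Now $Ph_1^2\le4f_2$ and $Ph_2^2\le4f_1$ by \eqref{hf}. Apply \eqref{young} again.
\end{proof}

\subsection{Iterated collisions with a fixed partner}

Place one vertex of the rectangle at the origin and the opposite vertex at $z$. The other two are
\begin{equation}\label{step}
v=\frac z2+\frac{|z|}2\sigma,\qquad w=z-v .
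\end{equation}
With $\sigma$ uniform on $\SP$, we regard $z\mapsto v$ as one step of a Markov chain. The number $\tau=|v|^2/|z|^2$ is uniform on $[0,1]$, and $|w|^2=(1-\tau)|z|^2$. Replacing $\sigma$ by $-\sigma$ exchanges $v$ and $w$.

\begin{lemma}\label{chain}
{\rm(i)} Suppose $z$ has a density at most $M$. On the event $\vep\le\tau\le1-\vep$, both $v$ and $w$ have densities at most $\vep^{-3/2}M$.

{\rm(ii)} The position $u$ after two steps from $z$ has a density $k(z,u)$. It vanishes unless $2|u|<|z|+\langle z,u/|u|\rangle$, and in that region
\[
\frac1{\pi|z|^2|u|}\le k(z,u)\le\frac1{\pi|z||u|^2}.
\]

{\rm(iii)} The position after three steps from $z$ has a density at least $c|z|^{-3}$ on the ball of radius $|z|/30$ about the origin.
\end{lemma}

\begin{proof}
(i) For fixed $\tau$, the step commutes with rotations and multiplies lengths by $\sqrt\tau$. It therefore maps Lebesgue measure to $\tau^{-3/2}$ times Lebesgue measure. The statement for $w$ follows by symmetry.

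(ii) The law of one step is $(\pi|z|)^{-1}\delta_0(\langle v,z-v\rangle)\dd v$. Hence
\[
k(z,u)=\frac1{\pi^2|z||u|}\int_\Pi\frac{\delta_0(\langle v,z-v\rangle)}{|v|}\dd S(v),\qquad\Pi=\{v:\langle u,v-u\rangle=0\}.
\]
On $\Pi$ we have $\langle v,z-v\rangle=A-|v-v_0|^2$ for some $v_0\in\Pi$ and $A\in\R$. The condition $A>0$ says that $\Pi$ cuts the sphere with diameter $[0,z]$, which is the stated condition on $u$. In that case the delta function has integral $\pi$ over $\Pi$, and $|u|\le|v|\le|z|$ on its support.

(iii) Fix $u$ with $0<|u|\le|z|/30$. With probability at least $1/4$, the first step has $1/4\le\tau\le3/4$ and the component of $v$ orthogonal to $z$ has nonnegative inner product with $u$. In that case
\[
|v|+\langle v,u/|u|\rangle\ge(1-\sqrt3/2)|z|/2>|z|/15\ge2|u| .
\]
So $k(v,u)\ge c|z|^{-3}$ by (ii).
\end{proof}

\subsection{The weight}

For $0<r\le1$ and $0<\kappa\le1/4$, define
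\begin{equation}\label{chi}
\chi(\rho)=\max\{1,(r+\rho)^{-\kappa}\},\qquad\chi(v)=\chi(|v|),
\end{equation}
and $\omega(v,w)=(\chi(v)-\chi(w))^2/\min\{\chi(v),\chi(w)\}$.

We integrate the first error in \eqref{wpt} over the two vertices $k,l$. For a pair $p,q$ put $s=|p-q|$, and let $\Pi$ be the plane through $p$ orthogonal to $q-p$. The pair is either a diagonal or a side of the rectangle. In the second case we use Carleman's representation \cite{V}. Under \eqref{upper} we obtain
\begin{equation}\label{Wdef}
\int B\sum f_if_j\,\omega_{kl}\dd m\le Cb\iint f(p)f(q)W(p,q)\dd p\dd q,
\end{equation}
where
\begin{multline*}
W(p,q)=(s^\gamma+s)\int_{\SP}\omega\Big(\frac{p+q+s\sigma}2,\frac{p+q-s\sigma}2\Big)\dd\sigma\\
+\frac1s\int_\Pi(\ell^{\gamma-1}+1)\,\omega(v,v+q-p)\dd S(v),
\end{multline*}
and $\ell=(s^2+|v-p|^2)^{1/2}$ is the length of the diagonal.

\begin{lemma}\label{W}
Let $0\le\gamma\le1/4$. Then $W\le C$ for $s\ge1$. For $s\le1$,
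\[
W(p,q)\le C\kappa\,s^\gamma\chi(|p|+s)\qquad\text{and}\qquad W(p,q)\le Cr^{-3}s .
\]
\end{lemma}

\begin{proof}
We have $\omega(v,w)\le(\chi(v)-1)^2+(\chi(w)-1)^2$ and $(\chi(v)-1)^2\le|v|^{-1/2}1_{|v|\le1}$. The last function has a bounded integral over every plane and every sphere. This proves the bound for $s\ge1$.

Let $s\le1$ and $|v-w|=s$. The Lipschitz bound for $\chi$ gives $\omega(v,w)\le r^{-3}s^21_{|v|\le2}$. Since $\ell^{\gamma-1}$ has a bounded integral over $\Pi\cap\{|v|\le2\}$, we get $W\le Cr^{-3}s$.

For the remaining bound, label the two points so that $|v|\le|w|$, and put $y=(r+|w|)/(r+|v|)$. Then $\chi(v)\le y^\kappa\chi(w)$ and $y-1\le s/(r+|v|)$. Hence
\begin{equation}\label{om}
\omega(v,w)\le\chi(w)(y^\kappa-1)^2\,1_{|v|\le1}\le C\kappa^2\chi(w)\min\{y,(y-1)^2\}\,1_{|v|\le1}.
\end{equation}

On the sphere, $|w|^2\ge(|p|^2+|q|^2)/2$, so $\chi(w)\le C\chi(|p|+s)$. The mean of $y$ is bounded, because the mean of $1/|v|$ over a sphere of radius $s/2$ is at most $2/s$. Thus the first term of $W$ is at most $C\kappa^2s^\gamma\chi(|p|+s)$.

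For the plane, we claim that for every $R\ge0$
\begin{equation}\label{plane}
\int_{\Pi\cap\{|v|\ge R\}}\omega(v,v+q-p)\dd S(v)\le C\kappa s^2\chi(R+s).
\end{equation}
Where $|v|\ge2s$, \eqref{om} bounds the integrand by $C\kappa^2s^2(r+|v|)^{-2-\kappa}$. On a plane $\dd S=2\pi|v|\dd|v|$, so this part is at most $C\kappa s^2(r+R+s)^{-\kappa}$. The region $|v|<2s$ occurs only if $R<2s$. There the integrand is at most
\[
C\kappa^2\chi(s)\Big(1+\frac s{|v|}+\frac s{|v+q-p|}\Big),
\]
whose integral is at most $C\kappa^2s^2\chi(s)$. This proves \eqref{plane}.

On $\{|v|\ge|p|/2\}$ we use $\ell^{\gamma-1}+1\le2s^{\gamma-1}$ and \eqref{plane} with $R=|p|/2$, which gives the required bound. On $\{|v|<|p|/2\}$ we have $\ell^{\gamma-1}+1\le Cx^{\gamma-1}$, where $x=\min\{1,|p|+s\}$. By \eqref{plane} with $R=0$, this region contributes at most
\[
C\kappa\,s\,x^{\gamma-1}\chi(s)\le C\kappa\,s^\gamma(s/x)^{1-\gamma-\kappa}\chi(x)\le C\kappa\,s^\gamma\chi(|p|+s).\qedhere
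\]
\end{proof}

\section{Solutions of cutoff equations}

\subsection{Conservation laws and entropy}

Let $f$ be a cutoff solution. Locally in time, $|\Lambda|\le C_T(f_1f_2+f_3f_4)$ and $h\le C_T(1+|v|^2)$. The integrability in Definition \ref{defsol} therefore justifies the usual symmetrization for all test functions of at most quadratic growth. In particular, mass, momentum and energy are conserved.

For a bounded weight $\chi\ge1$, put
\[
S_\chi(f)=\int\chi\big((1+f)\log(1+f)-f\log f\big)\dd v .
\]
The derivative of the bracket with respect to $f$ is $h$. Thus, for almost every $t$,
\begin{equation}\label{dS}
\frac{\mathrm d}{\mathrm dt}S_\chi(f)=\frac14\int B_K\Theta\,\Lambda\,\Delta(\chi h)\dd m .
\end{equation}
The bracket lies between $0$ and $Cf^{3/4}$. For $\chi=1$, and for all the weights \eqref{chi}, H\"older's inequality gives
\begin{equation}\label{Sbound}
0\le S_\chi(f)\le C(N+E)^{3/4}\Big(\int\frac{\chi^4\dd v}{(1+|v|^2)^3}\Big)^{1/4}\le S_*,
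\end{equation}
where $S_*$ depends only on $N$ and $E$. Define
\[
D(f)=\frac14\int B_K\Theta\,\dis\dd m,\qquad D_\chi(f)=\frac14\int B_K\Theta\,\chi_{\min}\dis\dd m .
\]
Taking $\chi=1$ in \eqref{dS}, we obtain the $H$-theorem in the form
\begin{equation}\label{H}
\int_0^\infty D(f(t))\dd t\le S_* .
\end{equation}

\subsection{Existence}

We use the standard estimate (see \cite[Section 2.2]{LL})
\begin{equation}\label{gain}
\iint f'g_*'\dd\sigma\dd v_*\le C\big(\|f\|_{L^\infty}\|g\|_{L^1}+\|g\|_{L^\infty}\|f\|_{L^1}\big).
\end{equation}

\begin{proposition}\label{exist}
Let $f_0\in L^1_2\cap L^\infty$ satisfy $f_0\ge ce^{-|v|^2/c}$ for some $c>0$. For each $K$ there is a cutoff solution of level $K$ with datum $f_0$, and it has all the orthogonal symmetries of $f_0$. Consequently every $G$-invariant datum $0\le f_0\in L^1_2$ has a $G$-invariant limit solution.
\end{proposition}

\begin{proof}
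Take $B_K=\min\{B,K\}$. Let $\theta:[0,\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,1]$ and to $0$ on $[3/2,\infty)$. Put
\[
\Theta=\theta\bigg(\min\bigg\{\frac{\max\{f_3,f_4\}}{\max\{K,\frac12\min\{f_1,f_2\}\}},\ \frac{\max\{f_1,f_2\}}{\max\{K,\frac12\min\{f_3,f_4\}\}}\bigg\}\bigg).
\]
This factor is symmetric, locally Lipschitz, and satisfies \eqref{Theta}.

Each term of $\Theta\Lambda$ is $f_1f_2$ or $f_3f_4$ times a locally Lipschitz function of $f_1,\dots,f_4$. By \eqref{gain}, the right side of \eqref{cut}, evaluated at $f_+$, is Lipschitz on bounded subsets of $L^1_2\cap L^\infty$. Picard's theorem gives a unique local solution, which inherits the symmetries of the datum. The loss term is $f_+$ times a bounded function, so $f\ge c_Tf_0$ on each compact interval of existence. The $L^1_2$ norm is conserved.

It remains to bound $M(t)=\|f(t)\|_{L^\infty}$. Consider a point where $f_1\ge\max\{2K,3M/4\}$. There the second quotient in the definition of $\Theta$ is at least $3/2$. So $\Theta\ne0$ requires
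\[
\max\{f_3,f_4\}<\tfrac32K\qquad\text{or}\qquad\max\{f_3,f_4\}<\tfrac34\min\{f_1,f_2\}.
\]
In the second case $\Lambda\le0$. In the first, $\Lambda\le(1+2M)\min\{f_3,2K\}\min\{f_4,2K\}$. By \eqref{gain}, $\partial_tf\le CK^2N(1+M)$ at every such point. Hence $M$ grows at most exponentially, and the solution is global.

A general datum is approximated by truncating it, adding a small Gaussian, and rescaling amplitude and velocity to restore $N$ and $E$. The corresponding cutoff solutions are bounded in $L^\infty((0,\infty);L^1)$, so a subsequence converges weakly-$*$.
\end{proof}

\begin{remark}\label{extend}
Suppose that a solution of \eqref{BN} has the properties in Definition \ref{defsol} for every $T<T^*$. We may follow it up to a time $T_K<T^*$ and continue it by Proposition \ref{exist}. Letting $T_K\to T^*$ gives a limit solution that coincides with it on $[0,T^*)$.
\end{remark}

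\section{Entropy dissipation and close pairs}

In this section time plays no role. The function $f$ is positive and finite, with mass $N$, and $B_K,\Theta$ are as in \eqref{cut}.

\subsection{Multi-step iteration}

Let $\Sigma(s)=\{z:s<|z|\le2s\}$. For $p\in\R^3$ and a constant $\Gamma>1$ to be chosen, define
\[
X_p(s)=\int_{\Sigma(s)}\min\{f(p+z),f(p)\}\dd z,
\]
\[
Y_p(s)=\frac1{f(p)}\int_{s/\Gamma\le|z|\le\Gamma s}\int_{\SP}\Theta\,\dis\dd\sigma\dd z .
\]
Here $\Theta$ and $\dis$ are evaluated at $(p,p+z,p+v,p+w)$, with $v,w$ given by \eqref{step}.

\begin{proposition}\label{iter}
There are absolute constants $\Gamma\ge L>1$ and $C$ such that the following hold.

{\rm(a)} If $s\ge s_K:=\Gamma(N/K)^{1/3}$, then
\begin{equation}\label{rec}
X_p(s)\le C\big(Y_p(s)+s^3\big)+\tfrac12L^{-1/2}X_p(Ls).
\end{equation}

{\rm(b)} If $f(p)\ge M\ge C(1+N/s^3)$, then
\[
\int_{\Sigma(s)}\min\{f(p+z),f(p)\}\,1_{f(p+z)\ge M}\dd z\le CY_p(s).
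\]
\end{proposition}

\begin{proof}
Translate so that $p=0$. Put $H_\ld=\{h\le\ld\}$ and $Z=\{f>K\}$, so that $|Z|\le N/K$.

{\bf Step 1: dissipative collisions.} For $h(0)\le\ld\le1$, let $\bad_\ld$ be the set of $(z,\sigma)$ satisfying one of the conditions
\begin{itemize}
\item[(B1)] $h(z)\le\ld$ and $\min\{h(v),h(w)\}>2\ld$;
\item[(B2)] $h(z)\le\ld$, $h(v)+h(w)>3\ld$ and $v,w\notin Z$;
\item[(B3)] $\max\{h(v),h(w)\}\le\ld$, $h(z)>9\ld/4$ and $v,w\notin Z$.
\end{itemize}
In each case $\Theta=1$ by \eqref{Theta}. For (B1) this follows from $e^{2\ld}-1\ge2(e^\ld-1)$. We claim that
\[
\int_{h(0)}^11_{\bad_\ld}(z,\sigma)\frac{\dd\ld}{\ld^2}\le\frac{C\,\Theta\,\dis}{f(0)} .
\]
If (B1) or (B2) holds for some $\ld$, these conditions contribute at most $1/h(z)\le2f(z)$, and Lemma \ref{updown}(i) applies. If (B3) holds for some $\ld$, it contributes at most $1/\ld_*$, where $\ld_*=\max\{h(v),h(w)\}$, and Lemma \ref{updown}(ii) applies with $\ld_*$. This proves the claim.

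Let $\beta(\ld)$ be the measure of $\bad_\ld\cap\{s/\Gamma\le|z|\le\Gamma s\}$ for $\mathrm dz\dd\sigma/4\pi$. Then
\begin{equation}\label{beta}
\int_{h(0)}^1\beta(\ld)\frac{\dd\ld}{\ld^2}\le CY_0(s).
\end{equation}

Fix an integer $m$, and put $\mu=7/5$ and $Q=108(9/4)^m$. For $h(0)\le\ld\le1/Q$, let
\[
A=H_\ld\cap\Sigma(s),\qquad\ld_k=108(9/4)^k\ld,\qquad\rho_k=\mu^ks/120 .
\]
Let $\bar\beta(\ld)$ be the sum of the values of $\beta$ at $\ld,2\ld,4\ld,12\ld,36\ld$ and $\ld_0,\dots,\ld_{m-1}$. In Steps 2--4 we assume that
\begin{equation}\label{small}
|A|>0,\qquad\bar\beta(\ld)\le\eta|A|,\qquad N/K\le\eta s^3,
\end{equation}
where $\eta>0$ is small depending on $m$. We take $\Gamma$ so large, depending on $m$ and $\eta$, that all the collisions used below have $s/\Gamma\le|z|\le\Gamma s$, and that $s\ge s_K$ implies the last condition in \eqref{small}.

{\bf Step 2: from a thin set to a set of positive fraction.} Start the chain \eqref{step} at a point $z_0$ uniformly distributed in $A$. Let $z_i$ and $\tau_i$ denote its positions and ratios. Define the events
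\[
\mathcal E_1=\{\tfrac14\le\tau_1\le\tfrac34,\ z_1\in H_{2\ld}\},\qquad\mathcal E_2=\mathcal E_1\cap\{\tfrac14\le\tau_2\le\tfrac34,\ z_2\in H_{4\ld}\}.
\]
If $z\in H_\ld$ and $(z,\sigma)\notin\bad_\ld$, then at least one of $v,w$ lies in $H_{2\ld}$, by (B1). The symmetry $\sigma\mapsto-\sigma$ therefore gives
\[
\mathbb P(\mathcal E_1)\ge\frac12\Big(\frac12-\frac{\beta(\ld)}{|A|}\Big).
\]
On $\mathcal E_1$ the density of $z_1$ is at most $8/|A|$, by Lemma \ref{chain}(i). The same argument then gives
\[
\mathbb P(\mathcal E_2)\ge\frac12\Big(\frac12\mathbb P(\mathcal E_1)-\frac{8\beta(2\ld)}{|A|}\Big)\ge\frac1{32}.
\]
On $\mathcal E_2$ we have $s/4\le|z_2|\le2s$. In that region the density of $z_2$ is at most $16/(\pi s^3)$, by Lemma \ref{chain}(ii). Hence
\begin{equation}\label{fat}
A':=H_{4\ld}\cap\{s/4\le|z|\le2s\}\qquad\text{satisfies}\qquad|A'|\ge cs^3 .
\end{equation}
This step used only $h(0)\le\ld\le1/4$ and $\beta(\ld)+\beta(2\ld)\le c|A|$.

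{\bf Step 3: from a positive fraction to almost a whole ball.} Start the chain again, now uniformly in $A'$, and make three steps. Let $\vep\in(0,1/4)$. Outside an event of probability $6\vep$, all three ratios lie in $[\vep,1-\vep]$. On the remaining event, all the points $z,v,w$ that occur have densities at most $C_\vep s^{-3}$, by Lemma \ref{chain}(i).

By (B2), a step from $z\in H_{\ld'}$ lands in $H_{3\ld'}$, unless $(z,\sigma)\in\bad_{\ld'}$ or one of $v,w$ lies in $Z$. We apply this with $\ld'=4\ld,12\ld,36\ld$. Since $|A|\le Cs^3$, \eqref{small} gives
\[
\mathbb P(z_3\notin H_{\ld_0})\le6\vep+C_\vep\frac{\bar\beta(\ld)+N/K}{s^3}\le6\vep+C_\vep\eta .
\]
Let $e_k$ be the fraction of the ball $\{|z|\le\rho_k\}$ that lies outside $H_{\ld_k}$. By Lemma \ref{chain}(iii), $z_3$ has density at least $cs^{-3}$ on $\{|z|\le\rho_0\}$. Therefore
\begin{equation}\label{e0}
e_0\le C\vep+C_\vep\eta .
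\end{equation}

{\bf Step 4: enlarging the ball.} Let $\rho_k<|z|\le\rho_{k+1}$ and $z\notin H_{\ld_{k+1}}$. Consider the directions $\sigma$ with $0.49\le\tau\le0.51$, which have probability $1/50$. Since $0.51\mu^2<1$, both $v$ and $w$ lie in $\{|u|\le\rho_k\}$. By (B3), either $(z,\sigma)\in\bad_{\ld_k}$, or one of $v,w$ lies in $Z$ or outside $H_{\ld_k}$.

By Lemma \ref{chain}(i), the set of such $z$ has measure at most $C\big(\beta(\ld_k)+N/K+e_k\rho_k^3\big)$. Thus
\[
e_{k+1}\le C(e_k+\eta).
\]
Choose $\vep$ and then $\eta$ small, depending only on $m$. With \eqref{e0} we obtain $e_m\le1/2$.

Put $L=\mu^m/240$, so that $\Sigma(Ls)=\{\rho_m/2<|z|\le\rho_m\}$. This shell occupies $7/8$ of the ball of radius $\rho_m$. Hence
\[
|H_{Q\ld}\cap\Sigma(Ls)|\ge c\mu^{3m}s^3\ge c\mu^{3m}|A|,
\]
where $c$ does not depend on $m$.

{\bf Step 5: integration over the levels.} Let $s\ge s_K$. Whether or not \eqref{small} holds, we have shown that for $h(0)\le\ld\le1/Q$
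\[
|H_\ld\cap\Sigma(s)|\le\eta^{-1}\bar\beta(\ld)+C\mu^{-3m}|H_{Q\ld}\cap\Sigma(Ls)| .
\]
Integrate this against $\mathrm d\ld/\ld^2$. By \eqref{hf}, the left side gives
\[
\int_{\Sigma(s)}\Big(\frac1{\max\{h(z),h(0)\}}-Q\Big)_+\dd z\ge X_0(s)-CQs^3 .
\]
This includes the case $h(0)>1/Q$, where the range of $\ld$ is empty. By \eqref{beta}, the first term on the right gives at most $C_mY_0(s)$. After the substitution $\ld\mapsto Q\ld$, the second gives at most $C\mu^{-3m}QX_0(Ls)$.

Since $9/4<\mu^{5/2}$, we can fix $m$ so large that $L>1$ and $C\mu^{-3m}Q\le\frac12L^{-1/2}$. Then $\eta$, $\Gamma$ and $C_m$ are absolute constants, and (a) follows.

For (b), put $\bar\ld=\min\{1/4,c's^3/N\}$. If $\ld\le\bar\ld$, then $|H_{4\ld}|\le8\ld N$ by \eqref{hf}. For small $c'$ this contradicts \eqref{fat}. So the hypothesis of Step 2 fails, and
\[
|H_\ld\cap\Sigma(s)|\le C\big(\beta(\ld)+\beta(2\ld)\big)\qquad(h(0)\le\ld\le\bar\ld).
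\]
Integrating against $\mathrm d\ld/\ld^2$ as before gives (b) for $M\ge2/\bar\ld$.
\end{proof}

\subsection{Estimates for pairs}

\begin{proposition}\label{pairs}
{\rm(a)} If \eqref{lower} holds with $\gamma=0$, then for $0<\rho\le1$
\begin{equation}\label{pair0}
\iint_{2s_K\le|p-q|\le\rho}f(p)f(q)\dd p\dd q\le C\Big(\frac{D(f)}a+\rho^{1/2}(N+N^2)\Big).
\end{equation}

{\rm(b)} Let \eqref{lower} hold with $0\le\gamma\le1$, let $\chi$ be given by \eqref{chi}, and put
\[
I(f)=\iint_{2s_K\le|p-q|\le1}f(p)f(q)\,|p-q|^\gamma\chi(|p|+|p-q|)\dd p\dd q .
\]
Then, with an absolute constant $C_1$,
\begin{equation}\label{pair1}
I(f)\le C_1\Big(\frac{D_\chi(f)}a+N+N^2\Big).
\end{equation}
\end{proposition}

\begin{proof}
Let $\xi>0$ be a function on $(0,\infty)$ with
\[
y^{-1/2}\xi(s)\le\xi(ys)\le y\,\xi(s)\qquad(y\ge1).
\]
Multiply \eqref{rec} by $\xi(s)$ and integrate against $\mathrm ds/s$ over $[s_K,1/\Gamma]$. The last term contributes at most
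\[
\frac12\int_{Ls_K}^{L/\Gamma}\xi(s)X_p(s)\frac{\dd s}s .
\]
The part with $s\le1/\Gamma$ is finite and is absorbed by the left side. The rest is at most $C\xi(1)N$. The distances $1/\Gamma\le|z|\le1$ also contribute at most $C\xi(1)N$, which covers the case $s_K>1/\Gamma$. By Fubini's theorem,
\begin{multline}\label{oneP}
\int_{2s_K\le|z|\le1}\xi(|z|)\min\{f(p+z),f(p)\}\dd z\\
\le\frac C{f(p)}\int_{|z|\le1}\int_{\SP}\xi(|z|)\,\Theta\,\dis\dd\sigma\dd z+C\xi(1)(1+N).
\end{multline}
We multiply by $f(p)$, integrate in $p$, and use
\[
f(p)f(q)\le\big(f(p)+f(q)\big)\min\{f(p),f(q)\}.
\]

For (a), take $\xi(s)=\min\{1,(\rho/s)^{1/2}\}$ and use $B_K\ge a$ for $|z|\le1$.

For (b), take $\xi(s)=s^\gamma\chi(|p|+s)$, so that $\xi(1)=1$. The weight in $I$ changes by a factor at most $2$ when $p$ and $q$ are exchanged. All four vertices of a rectangle in \eqref{oneP} lie within distance $|z|$ of $p$. Hence $a\,\xi(|z|)\le B_K\chi_{\min}$, and \eqref{pair1} follows.
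\end{proof}

\subsection{States of small dissipation}

We use two classical facts. Put $Q^+(g)=\iint g'g_*'\dd\sigma\dd v_*$.
\begin{itemize}
\item[(F1)] $Q^+$ maps bounded subsets of $L^2$ with support in a fixed ball to bounded subsets of $H^1(\R^3)$; see \cite{BD}.
\item[(F2)] If $0\le g\in L^1_2$ and $gg_*=g'g_*'$ almost everywhere, then $g=Ae^{-\beta|v-u|^2}$ for some $A\ge0$, $\beta>0$ and $u\in\R^3$; see \cite{CIP,V}.
\end{itemize}
Step 1 of the next proof is the usual compactness argument for convergence to equilibrium; compare \cite{Lu05}.

\begin{proposition}\label{lowD}
Let \eqref{lower} hold. For all $\vep,\rho>0$ there are $\delta>0$ and $K_0$, depending also on $B,N,E$, with the following property. If $K\ge K_0$, if $f$ has mass $N$ and second moment $E$, and if $D(f)\le\delta$, then some ball of radius $\rho$ carries mass at least $n_c-\vep$. If $f$ is invariant under a centering group, the ball can be centered at the origin.
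\end{proposition}

\begin{proof}
We may assume $\vep<n_c$. It suffices to show that any sequence $f^j$ with $K_j\to\infty$ and $D(f^j)\to0$ has a subsequence along which the conclusion eventually holds.

{\bf Step 1.} Let $g^j=f^j/(1+f^j)=e^{-h^j}$. We have $\dis\ge(g^j_1g^j_2-g^j_3g^j_4)^2$. Moreover $\Theta=1$ unless some vertex lies in $\{f^j>K_j\}$, a set of measure at most $N/K_j$. By \eqref{lower}, $g^j_1g^j_2-g^j_3g^j_4\to0$ locally in measure. Since $g^j\le\min\{1,f^j\}$ and the second moments are bounded, this convergence holds in $L^1(\mathrm dm)$. In particular
\[
4\pi\|g^j\|_{L^1}\,g^j-Q^+(g^j)\to0\qquad\text{in }L^1 .
\]
Truncating $g^j$ to a large ball changes $Q^+(g^j)$ by a uniformly small amount in $L^1$. By (F1), the sequence $Q^+(g^j)$ is therefore precompact in $L^1$. Along a subsequence, $g^j$ converges in $L^1$ and almost everywhere; this is also true if $\|g^j\|_{L^1}\to0$.

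By (F2), the limit is $g=Ae^{-\beta|v-u|^2}$, with $0\le A\le1$. Thus $f^j\to f^\infty:=g/(1-g)$ almost everywhere. By Fatou's lemma,
\[
\int|v-u|^2f^\infty\dd v\le\int|v|^2f^\infty\dd v\le E .
\]
For $A>0$ put $\mathrm{Li}_\alpha(A)=\sum_{k\ge1}A^kk^{-\alpha}$. The mass of $f^\infty$ equals
\[
\frac{\mathrm{Li}_{3/2}(A)}{\mathrm{Li}_{5/2}(A)^{3/5}}\Big(\frac{2\pi}3\int|v-u|^2f^\infty\dd v\Big)^{3/5}.
\]
The quotient is increasing in $A$, because $\mathrm{Li}_{3/2}^2\le\mathrm{Li}_{1/2}\mathrm{Li}_{5/2}$. Hence $\int f^\infty\le N_c$. By dominated convergence and tightness, $\limsup_j\int\min\{f^j,M\}\le N_c$ for every $M$. Consequently
\begin{equation}\label{high}
\liminf_{j\to\infty}\int_{\{f^j\ge M\}}f^j\dd v\ge n_c\qquad\text{for every }M .
\end{equation}

{\bf Step 2.} Choose $R$ with $E/R^2\le\vep/4$, and let $0<\rho'\le\rho$. Put $\nu_j=f^j1_{\{f^j\ge M,\ |v|\le R\}}\dd v$, where $M=C(1+8N/\rho'^3)$ and $C$ is the constant of Proposition \ref{iter}(b). By \eqref{high}, the mass $m_j$ of $\nu_j$ is eventually at least $n_c-\vep/2$.

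Apply Proposition \ref{iter}(b) on the finitely many dyadic shells that cover $\rho'\le|z|\le2R$. Multiply by $f^j(p)$ and integrate in $p$. The kernel is bounded below on the corresponding range of $z$, so
\[
\nu_j\otimes\nu_j\big(\{|p-q|>\rho'\}\big)\le C_{B,\rho',R}\,D(f^j)\to0 .
\]
Hence there are points $p_j$ with $\nu_j(\{|q-p_j|\le\rho'\})\ge m_j-o(1)$. This proves the first assertion.

If $f^j$ is invariant under a centering group, then so is $\nu_j$, and $\int v\dd\nu_j=0$. Thus
\[
\int|v|^2\dd\nu_j=\frac1{2m_j}\iint|p-q|^2\dd\nu_j\dd\nu_j\le\tfrac12N\rho'^2+o(1).
\]
Choose $\rho'$ with $N\rho'^2\le\vep\rho^2/2$ and apply Chebyshev's inequality.
\end{proof}

\section{The weighted entropy estimate}

\begin{proposition}\label{weighted}
There is an absolute constant $c_*>0$ with the following property. Let \eqref{lower} and \eqref{upper} hold with $0\le\gamma<\gamma_0=c_*a/b$, and let $G$ be centering. Let $0<\rho\le1/4$ and $r=2^{-j}\rho$ with $j\ge1$. If $K$ is so large that $2s_K\le r^3$, then every $G$-invariant cutoff solution of level $K$ satisfies
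\begin{equation}\label{west}
\int_t^{t+1}\Big(\int_{r<|v|\le\rho}f(\tau,v)\dd v\Big)^2\dd\tau\le C\rho^{\gamma_0-\gamma}\qquad(t\ge0).
\end{equation}
The constant depends only on $a,b,\gamma,N,E$.
\end{proposition}

\begin{proof}
The two bounds on $B$ imply $a\le2b$. We take $c_*\le1/8$, so that $\gamma_0\le1/4$, and use the weight \eqref{chi} with $\kappa=\gamma_0$. In this proof, $C'$ denotes constants depending only on $a,b,\gamma,N,E$.

{\bf Step 1.} Insert Lemma \ref{weightpt} into \eqref{dS}. In the error terms we use $B_K\Theta\le B$. The last error in \eqref{wpt} contributes at most
\[
Cb\int(\chi-1)^2\dd v\int(1+|v_*|)f_*\dd v_*\le C' .
\]
For the other error we use \eqref{Wdef} and Lemma \ref{W}. Pairs with $|p-q|\ge1$ contribute at most $CbN^2$. Pairs with $|p-q|\le2s_K$ contribute at most $Cb\,r^{-3}s_KN^2\le CbN^2$. The remaining pairs contribute at most $C_2b\kappa I(f)$, where $C_2$ is absolute. Therefore
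\[
\frac{\mathrm d}{\mathrm dt}S_\chi(f)\ge\frac12D_\chi(f)-C_2b\kappa I(f)-C' .
\]
By \eqref{pair1},
\[
\frac{\mathrm d}{\mathrm dt}S_\chi(f)\ge\Big(\frac a{2C_1}-C_2b\kappa\Big)I(f)-C' .
\]
The constants $C_1$ and $C_2$ do not depend on $\kappa$, $\gamma$ or $r$. We fix
\[
c_*=\min\Big\{\frac18,\frac1{4C_1C_2}\Big\}.
\]
The coefficient of $I(f)$ is then at least $a/(4C_1)$. Integrating in time and using \eqref{Sbound}, we obtain
\begin{equation}\label{Ibound}
\int_t^{t+1}I(f(\tau))\dd\tau\le C' .
\end{equation}

{\bf Step 2.} Let $s\in\{r,2r,\dots,\rho/2\}$, and let $m_s$ be the mass of $f$ in $\Sigma(s)$. The first moment of $f$ on this shell is fixed by $G$, so it vanishes. Hence
\[
\iint_{\Sigma(s)\times\Sigma(s)}|p-q|^2f(p)f(q)\dd p\dd q\ge2s^2m_s^2 .
\]
Pairs with $|p-q|<s$ contribute at most $s^2m_s^2$ to this integral, and all pairs satisfy $|p-q|\le4s$. So the pairs with $s\le|p-q|\le4s$ have mass at least $m_s^2/16$.

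These pairs lie in the domain of $I(f)$, where their weight is at least $s^\gamma(7s)^{-\kappa}$. The shells are disjoint, and therefore
\[
\sum_ss^{\gamma-\kappa}m_s^2\le CI(f).
\]
Since $\kappa>\gamma$, the Cauchy--Schwarz inequality gives
\[
\Big(\sum_sm_s\Big)^2\le C'\rho^{\kappa-\gamma}I(f).
\]
Together with \eqref{Ibound}, this proves \eqref{west}.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $f^j$ be the $G$-invariant cutoff solutions converging to $F$. For $\varphi\in C_c(\R^3)$, the functions $t\mapsto\int\varphi f^j(t)\dd v$ converge weakly-$*$ to $t\mapsto\int\varphi\dd F_t$. Time integrals of convex functions of them are therefore lower semicontinuous in the limit.

{\bf Step 1.} Let $0\le\varphi\le1$ be continuous, with compact support in $\{0<|v|<\rho\}$. Choose $r$ as in Proposition \ref{weighted}, so small that $\varphi=0$ on $\{|v|\le r\}$. Letting $j\to\infty$ in \eqref{west} gives
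\[
\int_t^{t+1}\Big(\int\varphi\dd F_\tau\Big)^2\dd\tau\le C\rho^{\gamma_0-\gamma}.
\]
Letting $\varphi$ increase to $1$ on $\{0<|v|<\rho\}$, we obtain \eqref{annulus}.

{\bf Step 2.} Put $d_{j,k}=\int_k^{k+1}D(f^j(t))\dd t$. Along a subsequence, $d_{j,k}\to d_k$ for every $k$. By \eqref{H}, $\sum_kd_k\le S_*$.

Given $\vep$, choose $\rho\le1/4$ so that the right side of \eqref{west} is at most $(\vep/3)^2$. Let $\delta$ be given by Proposition \ref{lowD} for $\vep/3$ and $\rho$. Fix $r$ as in Proposition \ref{weighted}, and a continuous $\varphi$ with $1_{|v|\le r}\le\varphi\le1_{|v|\le2r}$. For large $j$ and almost every $t$,
\[
\Big(n_c-\int\varphi f^j(t)\dd v\Big)_+\le\frac\vep3+N\,1_{D(f^j(t))>\delta}+\int_{r<|v|\le\rho}f^j(t,v)\dd v .
\]
Integrate over $[k,k+1]$, and use \eqref{west} and the Cauchy--Schwarz inequality. Let $j\to\infty$ and then $r\to0$. We obtain
\[
\int_k^{k+1}\big(n_c-F_t(\{0\})\big)_+\dd t\le\frac{2\vep}3+\frac{Nd_k}\delta .
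\]
The last term exceeds $\vep/3$ for at most $3NS_*/(\delta\vep)$ values of $k$. This proves \eqref{atom}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may assume $\vep<n_c$. Choose $\rho$ and $\delta_1$ so small that the right side of \eqref{pair0}, with $2\rho$ in place of $\rho$, is at most $\vep n_c/4$ whenever $D(f)\le\delta_1$. Let $\delta\le\delta_1$ and $K_\vep$ be given by Proposition \ref{lowD} for $\vep/2$ and $\rho$.

Suppose that $D(f(t))\le\delta$. Then the restriction $\nu$ of $f(t)\dd v$ to some ball of radius $\rho$ has mass $m\ge n_c-\vep/2\ge n_c/2$. By \eqref{pair0},
\[
\nu\otimes\nu\big(\{|p-q|>2s_K\}\big)\le\vep n_c/4\le\vep m/2 .
\]
So there is a point $p$ with $\nu(\{|q-p|>2s_K\})\le\vep/2$. Since $2s_K=2\Gamma(N/K)^{1/3}$, this gives \eqref{micro}. By \eqref{H}, the set of times with $D(f(t))>\delta$ has measure at most $T_\vep:=S_*/\delta$.

For a sequence of solutions, Fatou's lemma shows that the set of $t$ with $\liminf_jD(f^j(t))\ge\delta$ has measure at most $T_\vep$. At any other time, \eqref{micro} holds along a subsequence. The centers of the balls are bounded, and the measures are tight, because the second moment is $E$. A further subsequence therefore converges narrowly to a measure with an atom of mass at least $n_c-\vep$.
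\end{proof}

\begin{proof}[Proof of Corollary \ref{blow}]
Suppose that such a solution $f$ exists. On $[0,T]$ its loss rate is at most $C_T(1+|v|)$, so $f\ge f_0e^{-C_TT(1+|v|)}$. By \eqref{upper} and the bound in $L^1_3$, it satisfies the integrability condition of Definition \ref{defsol}. Thus $f$ is a cutoff solution of every level, with $B_K=B$ and $\Theta=1$, and $F_t=f(t,v)\dd v$ is a $G$-invariant limit solution. This measure has no atom, which contradicts \eqref{atom}.
\end{proof}

\end{document}
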